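\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obsv}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\ee}{\varepsilon}
\newcommand{\dsq}{\mathbin{\text{\textcircled{s}}}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Ent}{\mathsf H}
\DeclareMathOperator*{\Exp}{\mathbb E}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Derandomized Squares, Weighted Walks, and the Limits of Oblivious Amplification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
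We study how many sequences of edge labels are needed to stand in for all walks of length $n$, when the sequences must be chosen without looking at the graph. This is the setting in which the derandomized square of Rozenman and Vadhan (RANDOM 2005) is used as a generator, and it is the worst case counterpart of the recent average case results of Alev and Rao.

We prove that iterated derandomized squaring is optimal: for fixed degree, the seed length needed for spectral error $\ee$ is $\Theta(\log n\cdot\log(\log n/\ee))$. In particular, the factor $\log\log n$ cannot be removed by any choice of walks. If the walks may carry arbitrary real weights, we prove the lower bound $\Omega(\log n\cdot\sqrt{\log(1/\ee)})$, matching the known constructions. This determines the optimal seed length of weighted generators for unbounded-width permutation branching programs at error $1/n$ to be $\Theta(\log^{3/2}n)$.

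Finally, we show that operator amplification, in the sense of Jeronimo et al.~(FOCS 2022), cannot come within a constant factor of the Ramanujan bound using walks of length $O(\log(1/\ee))$. For walks of $t$ steps in degree $d\ge t$, the loss is at least $t^{\Omega(\log t)}$ whenever $\ee\le d^{-\Omega(t)}$. The rotating walks of Cohen and Maor (STOC 2023), which are tailored to the graph, lose only $O(t)$.
\end{abstract}

\section{Introduction}

\paragraph{Sparsifying Walks in the Worst Case.}
A walk of length $n$ in a $d$-regular graph is specified by a word of $n$ edge labels. Many constructions in pseudorandomness replace the $d^n$ possible words by a much smaller family, fixed before the graph is known. The basic example is the derandomized square $G\dsq H$ of Rozenman and Vadhan \cite{RV05}, which retains only those pairs of labels that form an edge of an auxiliary expander $H$. Iterating it $\log n$ times produces the generator of Impagliazzo, Nisan and Wigderson \cite{INW94}.

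Recent work shows that on typical graphs, powering and squaring can lose much less than their standard analyses suggest. Cohen and Maor \cite{CM23} interleave the steps of a walk on a high-girth Ramanujan graph with permutations of the vertices. They obtain \emph{rotating walks} of $t$ steps whose normalized second singular value $\ee$ satisfies
\begin{equation}\label{eq:rot}
\ee^2\cdot d^t\le e(t+1)+o(1).
\end{equation}
Cohen et al.~\cite{CCMP25} identify a sharp limit for the expansion of $G\dsq H$. Alev and Rao \cite{AR26} prove, by strong convergence, that both phenomena are typical for random graphs.

In the main applications of these operations, however, the graph is chosen by an adversary. We therefore ask whether some choice of words, built from random auxiliary graphs, rotations, or anything else, improves the known guarantees on \emph{all} graphs.

To make this precise, let a \emph{program} of length $n$ consist of a finite set $V$, of any size, and permutations $\pi_{i,a}$ of $V$ for $i\in[n]$ and $a\in\ZZ_d$. For a word $x\in\ZZ_d^n$, write $\Pi(x)$ for the matrix of $\pi_{n,x_n}\circ\cdots\circ\pi_{1,x_1}$. Walks and rotating walks on consistently labelled graphs are programs. For $\nu:\ZZ_d^n\to\RR$, consider the error matrix
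\begin{equation}\label{eq:err}
\sum_x\nu(x)\Pi(x)-\Exp_{x\in\ZZ_d^n}\Pi(x).
\end{equation}
We call $\nu$ a \emph{spectral $\ee$-sparsifier} if it is a probability distribution and \eqref{eq:err} has operator norm at most $\ee$ for every program. Its \emph{seed length} is $s=\log|\supp\nu|$. Iterated derandomized squaring achieves
\begin{equation}\label{eq:inw}
s=\log d+O\big(\log n\cdot\log(\log n/\ee)\big),
\end{equation}
see \cite{HPV21,CHLTW23} and Proposition~\ref{prop:upper}. Hoza, Pyne and Vadhan \cite{HPV21} prove a lower bound of order $\log n\cdot\log(1/\ee)$, up to a factor $\log\log(1/\ee)$. Their bound leaves room for seed length $O(\log n)$ at constant error.

\paragraph{Weights and Amplification.}
There are two established ways to relax the problem. The first, due to Braverman, Cohen and Garg \cite{BCG20}, is to allow negative weights. We call $\nu:\ZZ_d^n\to\RR$ a \emph{weighted $\ee$-sparsifier} if, for every program, every entry of \eqref{eq:err} has absolute value at most $\ee$. This is a weighted pseudorandom generator for permutation branching programs of unbounded width with one accepting vertex. Pyne and Vadhan \cite{PV21} showed that weights can beat every probability distribution. After improvements by Chen et al.~\cite{CHLTW23} and by Cheng and Wu \cite{CW25}, the known bound for $d=2$ is
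\begin{equation}\label{eq:wprg}
s=O\Big(\log n\cdot\big(\log\log n+\sqrt{\log(1/\ee)}\,\big)+\log(1/\ee)\Big).
\end{equation}
To our knowledge, it was open whether $s=O(\log(n/\ee))$ is possible, even without explicitness. Hitting sets of that seed length do exist \cite{HPV21}.

The second relaxation is to assume that the graph is already an expander. Following Jeronimo, Mittal, Roy and Wigderson \cite{JMRW22}, we call a distribution $\mu$ on $\ZZ_d^t$ a \emph{$(\lambda,\ee)$-amplifier} if every function $f$ from $\ZZ_d$ to square matrices of any fixed size satisfies
\begin{equation}\label{eq:amp}
\max_a\|f(a)\|\le1,\quad \big\|\Exp_a f(a)\big\|\le\lambda
\qquad\Longrightarrow\qquad
\Big\|\Exp_{x\sim\mu}f(x_t)\cdots f(x_1)\Big\|\le\ee .
\end{equation}
Extending Ta-Shma's construction \cite{TS17}, they obtain support size $\ee^{-2-o(1)}$ for fixed $d$ and $\lambda<1$. Support size $O(\ee^{-2})$ would turn every bounded degree expander into one that is Ramanujan up to a constant factor, and they raise the problem of reducing the $o(1)$ term.

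\paragraph{Our Results.}
In the first two theorems, $n$ is sufficiently large, $d\ge2$ is arbitrary, and $2^{-n^{1/3}}\le\ee\le1/2$. We first show that no family of walks improves on \eqref{eq:inw}.

\begin{theorem}[Restatement of Theorem~\ref{thm:spectral}]\label{thm:one}
Every spectral $\ee$-sparsifier of length $n$ has seed length $\Omega\big(\log n\cdot\log(\log n/\ee)\big)$.
\end{theorem}

With a logarithmic seed the approximation fails almost completely. For the derandomized square this holds however the auxiliary graphs are chosen.

\begin{corollary}[Informal Restatement of Corollary~\ref{cor:dsq}]
For any auxiliary graphs $H_1,\dots,H_{\log n}$ of bounded degree, there is a regular digraph $G$ such that the random walk matrices of $G\dsq H_1\dsq\cdots\dsq H_{\log n}$ and $G^n$ are at distance at least $1-n^{-\Omega(1)}$ in operator norm.
\end{corollary}

Our next result shows that the square root in \eqref{eq:wprg} is necessary.

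\begin{theorem}[Simplified Version of Theorem~\ref{thm:weighted}]\label{thm:two}
If $\log(1/\ee)\ge(\log\log n)^2$, then every weighted $\ee$-sparsifier of length $n$ has seed length $\Omega\big(\log n\cdot\sqrt{\log(1/\ee)}\,\big)$. No bound on the weights is assumed.
\end{theorem}

This matches \eqref{eq:wprg} up to a constant factor whenever $(\log\log n)^2\le\log(1/\ee)\le\log^2n$. At $\ee=1/n$ and $d=2$, the optimal seed lengths of hitting sets, weighted generators and generators for this model are thus $\Theta(\log n)$, $\Theta(\log^{3/2}n)$ and $\Theta(\log^2n)$. The exponent $3/2$, familiar from the algorithm of Saks and Zhou \cite{SZ99}, is therefore a real limit for oblivious walks. In contrast, algorithms that inspect the graph estimate the same quantities in space nearly logarithmic in the size of the input and in $1/\ee$ \cite{AKMPSV20}. We also extend the lower bound to adaptive and non-linear estimators that query matrix coefficients (Corollary~\ref{cor:query}).

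The hard instances in both theorems can be taken to be rotating walks over an undirected graph (Remark~\ref{rem:rotating}). Their number of vertices depends on the sparsifier, so the theorems concern guarantees that do not depend on the number of vertices.

Finally, we turn to amplification.

\begin{theorem}[Restatement of Theorem~\ref{thm:amp}]\label{thm:three}
For every $\beta\in(0,1]$ there are $c,t_0>0$ such that the following holds. If $t\ge t_0$, $\lambda\ge\sqrt{2/d}$ and $\ee\le d^{-\beta t}$, then every $(\lambda,\ee)$-amplifier $\mu$ on $\ZZ_d^t$ satisfies
\[
\ee^2\cdot|\supp\mu|\ \ge\ \min\{d,\lambda^2dt\}^{\,c\log t}.
\]
\end{theorem}

The hypothesis on $\lambda$ includes the Ramanujan value $2\sqrt{d-1}/d$. For fixed $d$ and $\lambda$, and walks of length $O(\log(1/\ee))$ as in \cite{JMRW22}, the support must have size $\ee^{-2}\log^{\Omega(1)}(1/\ee)$. For $d\ge t$ the loss is $t^{\Omega(\log t)}$, so the linear loss in \eqref{eq:rot} has no oblivious operator analogue. We do not claim that Theorem~\ref{thm:three} is tight. It also does not restrict arguments that use special properties of scalar functions.

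\paragraph{Other Related Work.}
Our starting point is an idea of \cite{HPV21}: if two adjacent blocks of a word predict each other, a program can detect this by recording the first block, swapping the record for a prediction, and erasing the second block. They combine this with an entropy recursion over scales. Our three theorems come from three ways of combining many such tests at little cost. In \cite{HPV24}, the same authors prove lower bounds, including a $\log\log$ factor over large alphabets, for analyses of the generator of \cite{INW94} that use only the spectral gaps of the auxiliary graphs. Theorem~\ref{thm:one} applies to every distribution.

For scalar amplification, Cohen and Cohen \cite{CC26} improve Ta-Shma's overhead by reusing a logarithmic number of registers. The factor $d^{\Omega(\log t)}$ that Theorem~\ref{thm:three} gives for $\lambda\ge d^{-1/3}$ has the same shape as this register cost. Hsieh, Mohanty and Zhang \cite{HMZ26} amplify scalars using free expanders, and remark that their construction does not extend to operators. Dogon and Maor \cite{DM26} study the typical behavior of the zig-zag product through strong convergence.

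\subsection*{AI Disclosure.}
This manuscript was written by an AI model. Its proofs have not been formally verified.

\section{Preliminaries}

Logarithms are to base $2$. Throughout, $d\ge2$, and $n$ exceeds a sufficiently large absolute constant. We write $x_I$ for the restriction of a word $x$ to an interval $I$ of positions.

\subsection{Programs and Rotating Walks}

We also consider programs that read only the positions of an interval $I$. Suppose that some states have a coordinate in $\ZZ_d^I$. The program \emph{records $I$} in that coordinate if, at each position $i\in I$, it adds $x_i$ to the $i$-th entry. The total effect is to add $x_I$. A fixed permutation applied between two positions is absorbed into the preceding step.

\begin{remark}\label{rem:rotating}
Every program that we construct has steps of the form $\pi_{i,a}=\sigma_i\circ\tau_{i,a}$, where $a\mapsto\tau_{i,a}$ is an action of $\ZZ_d$. On $V\times\ZZ_n$, put
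\[
\tau_a(w,i)=(\tau_{i,a}w,\,i)\qquad\text{and}\qquad\sigma(w,i)=(\sigma_iw,\,i+1).
\]
Since $\tau_{-a}=\tau_a^{-1}$, the permutations $\tau_a$ label an undirected $d$-regular graph, with loops allowed. The rotating walk over this graph with the single rotation $\sigma$ simulates the program on $V\times\{1\}$. So does the ordinary walk on the consistently labelled digraph with labels $\sigma\circ\tau_a$.
\end{remark}

\subsection{Iterated Derandomized Squaring}

Let $W_0=\ZZ_d$. Given a regular graph $H_j$ whose vertex set is the multiset $W_{j-1}$, let $W_j$ consist of the concatenations $ww'$ over the directed edges $(w,w')$ of $H_j$. The edges of $G\dsq H_1\dsq\cdots\dsq H_j$ are the walks in $G$ with labels in $W_j$. The following bound is known. We include the argument, which uses singular value approximation as in \cite{APPSV23,CHLTW23}, to have it in exactly the norm of Theorem~\ref{thm:one}.

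\begin{proposition}\label{prop:upper}
Let $n=2^r$ and $\ee\le1$. If each $H_j$ has normalized second singular value at most $\omega=\ee/(8r^2)$, then the uniform distribution on $W_r$ is a spectral $\ee$-sparsifier.
\end{proposition}

\begin{proof}
For a contraction $A$, put $D_A(u)=\|u\|^2-\|Au\|^2$. Then $D_{BA}(u)=D_A(u)+D_B(Au)$ and $D_{A^*}(Au)\le D_A(u)$. For a program of length $2^j$, let $A$ and $\tilde A$ be the averages of $\Pi(x)$ over all words and over $W_j$. We claim that
\[
|\langle v,(\tilde A-A)u\rangle|\le\ee_j\sqrt{D_A(u)D_{A^*}(v)},
\qquad \ee_0=0,\quad \ee_{j+1}=\ee_j+\ee_j^2+\omega(1+2\ee_j).
\]
Assume this for the two halves $A,B$ of a program of length $2^{j+1}$, and put $Q=(D_{BA}(u)D_{(BA)^*}(v))^{1/2}$. We expand
\[
\tilde B\tilde A-BA=(\tilde B-B)A+B(\tilde A-A)+(\tilde B-B)(\tilde A-A).
\]
By Cauchy--Schwarz, the first two terms together contribute at most $\ee_jQ$. The third contributes at most $\|(\tilde B-B)^*v\|\,\|(\tilde A-A)u\|\le\ee_j^2Q$. By the expander mixing lemma for vector valued functions, replacing independent halves by an edge of $H_{j+1}$ contributes at most $\omega(D_{\tilde A}(u)D_{\tilde B^*}(v))^{1/2}$. Moreover,
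\[
D_{\tilde A}(u)\le D_A(u)+2|\langle Au,(\tilde A-A)u\rangle|\le(1+2\ee_j)D_A(u),
\]
and likewise for $\tilde B^*$. This proves the claim. Induction now gives $\ee_j\le2j\omega$ for $j\le r$, so $\ee_r\le\ee$.
\end{proof}

Expanders of degree $\mathrm{poly}(1/\omega)$ yield \eqref{eq:inw}. Other lengths are handled by padding with identity steps.

\subsection{Rigid Words}\label{sub:rigid}

Fix a non-empty set $S\subseteq\ZZ_d^n$ of size $2^s$, where $s\le\sqrt n/2$. Fix also an arity $b\in\{2,4\}$ and an integer $\kappa\ge1$, and put
\[
h=\lfloor\log_b\sqrt n\rfloor,\qquad\Delta=2^\kappa .
\]
Divide $[n]$ into $b^h$ consecutive intervals, each of length at least $\lfloor\sqrt n\rfloor$. These are the leaves of a complete $b$-ary tree of height $h$. For a node $v$, let $I_v$ be the union of the leaves below it, and put
\[
c_v(x)=|\{y\in S: y_{I_v}=x_{I_v}\}| .
\]
If $v'$ is a child of $v$, then $c_{v'}(x)\ge c_v(x)$.

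\begin{defn}
A word $x$ is \emph{rigid} at an internal node $v$ if $c_v(x)\ge1$ and $c_{v'}(x)\le\Delta\, c_v(x)$ for every child $v'$ of $v$. It is \emph{foreign} if $c_\ell(x)=0$ for every leaf $\ell$.
\end{defn}

Rigidity at $v$ depends only on $x_{I_v}$. We write $\mathcal R_v\subseteq\ZZ_d^{I_v}$ for the set of rigid restrictions. A foreign word is rigid nowhere.

\begin{lemma}\label{lem:rigid}
\begin{enumerate}[(i)]
\item For any two children $v',v''$ of $v$, the set $\mathcal R_v$ can be partitioned into $\Delta$ classes, possibly empty, such that the restriction maps to $I_{v'}$ and to $I_{v''}$ are both injective on each class.
\item A uniformly random word is foreign with probability at least $1-2^{-\sqrt n/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), view each element of $\mathcal R_v$ as an edge joining its restrictions to $I_{v'}$ and $I_{v''}$. The edges $y$ at a given vertex $p\in\ZZ_d^{I_{v'}}$ satisfy $c_v(y)\ge c_{v'}(p)/\Delta>0$, and their counts $c_v(y)$ sum to at most $c_{v'}(p)$. So there are at most $\Delta$ of them, and the same holds on the other side. By K\H{o}nig's edge coloring theorem, this bipartite multigraph is a union of $\Delta$ matchings.

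For (ii), a union bound over the leaves and over $S$ bounds the probability of not being foreign by $\sqrt n\,2^{s-\lfloor\sqrt n\rfloor}\le2^{-\sqrt n/3}$.
\end{proof}

\section{Optimality of Derandomized Squaring}

\subsection{Overview}

In this section we prove the following theorem.

\begin{theorem}\label{thm:spectral}
There is an absolute constant $c>0$ such that, for $2^{-n^{1/3}}\le\ee\le1/2$, every spectral $\ee$-sparsifier of length $n$ has seed length at least $c\log n\cdot\log(\log n/\ee)$.
\end{theorem}

It will follow from a bound on the error of an arbitrary distribution.

\begin{proposition}\label{prop:error}
Let $\mu$ be a distribution on $\ZZ_d^n$ with seed length $s\le\sqrt n/2$, and let $h=\lfloor\frac14\log n\rfloor$. There is a program for which the error matrix \eqref{eq:err} of $\mu$ has norm at least
\[
1-\exp\Big(-\frac h{32}\,2^{-16s/h}\Big)-2^{-\sqrt n/3}.
\]
\end{proposition}

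\paragraph{Proof Idea.}
A word of the support is rigid at most nodes, and at such a node a prediction succeeds with probability $1/\Delta$. We want these chances to accumulate over the $h$ levels. A single walker could try once at each level, but a reversible program cannot merge the $h$ ways of succeeding into one target. We therefore use many walkers and equally many targets. Every failure then leaves a vacant target, and a later success sends the walkers that failed in one subtree to the vacancies of another.

\subsection{The Rescue Program}

We use Section~\ref{sub:rigid} with $S=\supp\mu$, $b=4$ and $\kappa=\lfloor16s/h\rfloor+1$. At each internal node $v$, apply Lemma~\ref{lem:rigid}(i) to the second and third children. Let $\mathcal M_v$ be one of the $\Delta$ classes, chosen uniformly and independently for the different nodes.

For each node $v$ of height $r$, we build a program on $I_v$ with state set $V_v$, together with sets $\In_v,\Out_v\subseteq V_v$ of size $4^r$. One walker starts at each state of $\In_v$, and it \emph{succeeds} if it ends in $\Out_v$. Writing $\pi_v(x)$ for the permutation computed by the program, we put
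\[
X_v(x)=\pi_v(x)(\In_v)\setminus\Out_v,\qquad
Y_v(x)=\pi_v(x)^{-1}(\Out_v)\setminus\In_v .
\]
Thus $X_v(x)$ holds the final states of the failed walkers, and $Y_v(x)$ holds the unused starting states that lead to a target. These two sets have the same size, which we denote by $D_v(x)$.

At a leaf, we take $V_v=\{0,1\}$, $\In_v=\{0\}$, $\Out_v=\{1\}$, and identity steps.

At an internal node $v$, we index the objects belonging to the children by $1,\dots,4$. We enlarge the state sets of the outer children to
\[
V_1'=\Out_1\sqcup\big((V_1\setminus\Out_1)\times\ZZ_d^{I_2}\big),\qquad
V_4'=\In_4\sqcup\big((V_4\setminus\In_4)\times\ZZ_d^{I_3}\big),
\]
and regard $V_1\subseteq V_1'$ and $V_4\subseteq V_4'$ by identifying $w$ with $(w,0)$. We set $V_v=V_1'\sqcup V_2\sqcup V_3\sqcup V_4'$. The sets $\In_v$ and $\Out_v$ are the unions of the corresponding sets of the children. The program acts as follows, fixing all states that are not mentioned.
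\begin{enumerate}[(i)]
\item While reading $I_k$, it runs the program of the $k$-th child on $V_k$.
\item It records $I_2$ in the added coordinate of $V_1'$, and records $I_3$ in the added coordinate of $V_4'$.
\item Between $I_2$ and $I_3$, it applies a fixed product of transpositions. For each $y=(y_1,y_2,y_3,y_4)\in\mathcal M_v$, we choose $\min\{D_1(y_1),D_4(y_4)\}$ disjoint pairs $(w,w')\in X_1(y_1)\times Y_4(y_4)$, and exchange $(w,y_2)\in V_1'$ with $(w',-y_3)\in V_4'$.
\end{enumerate}
Distinct elements of $\mathcal M_v$ differ both in $y_2$ and in $y_3$. Hence the transpositions in (iii) are disjoint.

\begin{lemma}\label{lem:rescue}
For every word $x$ we have $D_v\le D_1+D_2+D_3+D_4$. If $x_{I_v}\in\mathcal M_v$, then
\[
D_v\le D_2+D_3+\max\{D_1,D_4\}.
\]
If $x$ is foreign, then no walker succeeds.
\end{lemma}

\begin{proof}
A walker that succeeds in the program of its own child also succeeds at $v$. Indeed, the states of $\Out_1$ are fixed after $I_1$, the states of $\In_4$ are fixed before $I_4$, and (ii) and (iii) do not touch $V_2$ or $V_3$. This gives the first bound.

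Suppose that $x_{I_v}=y\in\mathcal M_v$, and let $(w,w')$ be a pair chosen for $y$. A failed walker of the first child is at $w$ after $I_1$, and at $(w,y_2)$ once $I_2$ has been recorded. It is moved to $(w',-y_3)$, and is at $(w',0)$ after $I_3$. Since $w'\in Y_4(y_4)$, it ends in $\Out_4$. This gives $\min\{D_1,D_4\}$ additional successes.

If $x$ is foreign, then $x_{I_2}$ is not the second block of any element of $\mathcal M_v$. So (iii) moves no walker, and every walker that fails in its own child fails at $v$. The last statement follows by induction.
\end{proof}

\subsection{Bounding the Number of Failures}

For a node $v$ of height $r$, let $\delta_v=D_v/4^r$ be the fraction of walkers that fail. Define $\theta>0$ by $\Delta^{-\theta}=1-1/\Delta$.

\begin{lemma}\label{lem:potential}
For every $x\in S$ and every node $v$ of height $r$,
\[
\Exp\,\delta_v(x)^2\le\Big(1-\frac1{4\Delta}\Big)^{r}\Big(\frac{|S|}{c_v(x)}\Big)^{\theta},
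\]
where the expectation is over the choice of the classes.
\end{lemma}

\begin{proof}
At a leaf the right hand side is at least $1$. At an internal node, Lemma~\ref{lem:rescue} and Cauchy--Schwarz give $\delta_v^2\le\frac14\sum_k\delta_k^2$ always, and $\delta_v^2\le\frac3{16}\sum_k\delta_k^2$ when $x_{I_v}\in\mathcal M_v$.

If $x$ is rigid at $v$, the latter event has probability $1/\Delta$ and is independent of $\delta_1,\dots,\delta_4$. Hence
\[
\Exp\,\delta_v^2\le\Big(1-\frac1{4\Delta}\Big)\cdot\frac14\sum_k\Exp\,\delta_k^2,
\]
and the induction hypothesis together with $c_k(x)\ge c_v(x)$ gives the claim.

If $x$ is not rigid at $v$, then some child has $c_k(x)>\Delta c_v(x)$, because $x\in S$. Therefore
\[
\frac14\sum_kc_k(x)^{-\theta}\le\frac{3+\Delta^{-\theta}}4\,c_v(x)^{-\theta}=\Big(1-\frac1{4\Delta}\Big)c_v(x)^{-\theta},
\]
and the claim again follows from the induction hypothesis.
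\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:error}]
Let $\delta$ be the failure fraction at the root. Since $\Delta\ge2$ and $s/\kappa\le h/16$, we have
\[
|S|^\theta=(1-1/\Delta)^{-s/\kappa}\le e^{2s/(\kappa\Delta)}\le e^{h/(8\Delta)}.
\]
Lemma~\ref{lem:potential} thus gives $\Exp\delta(x)^2\le e^{-h/(8\Delta)}$ for every $x\in S$. We fix a choice of classes for which $\Exp_{x\sim\mu}\delta(x)\le e^{-h/(16\Delta)}$.

Let $u$ and $u'$ be the unit vectors proportional to the indicators of $\In$ and $\Out$ at the root. Then $\langle u',\Pi(x)u\rangle=1-\delta(x)$. This vanishes on foreign words, so its uniform mean is at most $2^{-\sqrt n/3}$ by Lemma~\ref{lem:rigid}(ii). Its mean under $\mu$ is at least $1-e^{-h/(16\Delta)}$. Finally, $\Delta\le2\cdot2^{16s/h}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
If $s>\sqrt n/2$, the bound holds because $\log(1/\ee)\le n^{1/3}$. Otherwise, put $z=\frac h{32}2^{-16s/h}$. Since $2^{-\sqrt n/3}\le\ee/2$, Proposition~\ref{prop:error} gives $1-e^{-z}\le3\ee/2\le3/4$, and hence $z\le3\ee$. This rearranges to
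\[
s\ge\frac h{16}\log\frac h{96\,\ee},
\]
which implies the theorem for large $n$.
\end{proof}

\begin{corollary}\label{cor:dsq}
Fix $d,k\ge2$. There is $c>0$ such that the following holds for all large $n=2^r$. For any auxiliary graphs $H_1,\dots,H_r$ of degree at most $k$, there is a consistently labelled $d$-regular digraph $G$ for which the random walk matrices of $G\dsq H_1\dsq\cdots\dsq H_r$ and $G^n$ are at distance at least $1-n^{-c}$ in operator norm.
\end{corollary}

\begin{proof}
The uniform distribution on $W_r$ has $s\le\log d+r\log k$, so $s/h\le5\log k$ for large $n$. Apply Proposition~\ref{prop:error} and Remark~\ref{rem:rotating}.
\end{proof}

\section{Weighted Walks}

\subsection{Overview}

We prove a trade-off that also accounts for the total weight $W=\sum_x|\nu(x)|$. The program with one state shows that $W\ge1-\ee$ for every weighted $\ee$-sparsifier.

\begin{theorem}\label{thm:weighted}
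There are absolute constants $C,c>0$ such that the following holds for $2^{-n^{1/3}}\le\ee\le1/2$. Every weighted $\ee$-sparsifier of length $n$, with seed length $s$ and total weight $W$, satisfies
\begin{equation}\label{eq:tradeoff}
\log\frac1\ee\le C\Big(1+\frac{\min\{s,\log 2W\}}{\log n}\Big)\Big(\frac s{\log n}+\log\log n\Big).
\end{equation}
In particular, if $\log(1/\ee)\ge(\log\log n)^2$, then $s\ge c\log n\cdot\sqrt{\log(1/\ee)}$.
\end{theorem}

At $\ee=1/n$, inequality \eqref{eq:tradeoff} also shows that polynomially bounded weights force $s=\Omega(\log^2n)$. Superpolynomial weights are therefore necessary for any asymptotic gain over probability distributions.

\paragraph{Proof Idea.}
A test that merely correlates with the support says nothing about unbounded weights. We need a linear combination of programs that vanishes on the \emph{whole} support, has uniform mean close to $1$, and has small coefficients. Along a path from a leaf to the root, we classify words by their lowest rigid node. This partition is exact, and each of its parts is a sum of $\Delta$ programs. For a random path, a given word of the support escapes the classification with probability $n^{-\Omega(1)}$. So about $s/\log n$ paths suffice, and each costs a factor of about $2^{O(s/\log n)}$.

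\subsection{A Test that Vanishes on the Support}

Call $B:\ZZ_d^n\to\{0,1\}$ a \emph{basic test} if $B(x)$ is a fixed entry of $\Pi(x)$ for some program. Let $\|F\|_*$ be the least value of $\sum_i|\alpha_i|$ over all representations $F=\sum_i\alpha_iB_i$ by basic tests. The constant $1$ is a basic test. So is the product of two basic tests, by running both programs on the product of their state sets. Hence $\|FF'\|_*\le\|F\|_*\|F'\|_*$. Every weighted $\ee$-sparsifier satisfies
\begin{equation}\label{eq:dual}
\Big|\sum_x\nu(x)F(x)-\Exp_xF(x)\Big|\le\ee\|F\|_* .
\end{equation}

We use Section~\ref{sub:rigid} with an arbitrary set $S$, with $b=2$, and with $\kappa=\lfloor5s/h\rfloor+1$. For a leaf $\ell$, let $F_\ell(x)$ be the indicator that $x$ is rigid at no ancestor of $\ell$.

\begin{lemma}\label{lem:norm}
For every leaf $\ell$, we have $\|F_\ell\|_*\le1+h\Delta$.
\end{lemma}

\begin{proof}
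Let $I,I'$ be consecutive intervals, and let $\mathcal M\subseteq\ZZ_d^I\times\ZZ_d^{I'}$ be a matching. As observed in \cite{HPV21}, the indicator of $(x_I,x_{I'})\in\mathcal M$ is a basic test. To see this, take the state set $\ZZ_d^I\sqcup\ZZ_d^{I'}$ and start at the zero of the first part. Record $I$ in the first part, exchange $p$ with $-q$ for every $(p,q)\in\mathcal M$, and record $I'$ in the second part. The walk ends at the zero of the second part exactly when $(x_I,x_{I'})\in\mathcal M$.

By Lemma~\ref{lem:rigid}(i), it follows that the indicator of any subset of $\mathcal R_v$ has norm at most $\Delta$. Let $v_1,\dots,v_h$ be the ancestors of $\ell$, from its parent to the root. Then
\[
F_\ell(x)=1-\sum_{j=1}^h\mathbf 1\big[x\text{ is rigid at }v_j\text{ and at none of }v_1,\dots,v_{j-1}\big].
\]
The intervals $I_{v_1},\dots,I_{v_{j-1}}$ lie inside $I_{v_j}$. So the $j$-th event depends only on $x_{I_{v_j}}$, and it is a subset of $\mathcal R_{v_j}$.
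\end{proof}

\begin{lemma}\label{lem:escape}
For every $x\in S$ and a uniformly random leaf $\ell$, we have $\Pr[F_\ell(x)=1]\le2^{-h/5}$.
\end{lemma}

\begin{proof}
Let $p_v$ be the probability that a uniformly random downward path starting at $v$ contains no node at which $x$ is rigid. We claim that
\[
p_v\le(3/4)^r\big(|S|/c_v(x)\big)^{1/\kappa}
\]
when $v$ has height $r$. This is clear at a leaf, and $p_v=0$ if $x$ is rigid at $v$. Otherwise, one child of $v$ has count larger than $2^\kappa c_v(x)$, and the other has count at least $c_v(x)$. Averaging the bounds for the two children gains the factor $\frac12(\frac12+1)=\frac34$.

At the root, we use $|S|^{1/\kappa}\le2^{h/5}$ and $3/4\le2^{-2/5}$.
\end{proof}

For independent uniform leaves $\ell_1,\dots,\ell_m$, put $F=F_{\ell_1}\cdots F_{\ell_m}$. This function takes values in $\{0,1\}$ and equals $1$ on foreign words. By Lemmas~\ref{lem:rigid}(ii), \ref{lem:norm} and~\ref{lem:escape},
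\begin{equation}\label{eq:product}
\Exp_xF(x)\ge\frac34,\qquad
\log\|F\|_*\le m\big(\kappa+\log(h+1)\big),\qquad
\Pr[F(x)=1]\le2^{-mh/5}\quad(x\in S).
\end{equation}
The first two statements hold for every choice of the leaves.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
If $s>\sqrt n/2$, then \eqref{eq:tradeoff} is immediate from $\log(1/\ee)\le n^{1/3}$. Otherwise, take $S=\supp\nu$, put $q=\min\{s,\log2W\}$, and let $m=\lceil5(q+2)/h\rceil$.

If $q=s$, the expected number of $x\in S$ with $F(x)=1$ is at most $1/4$. So for some choice of leaves, $F$ vanishes on $S$. If $q=\log2W$, the expectation of $\sum_x|\nu(x)|F(x)$ is at most $1/8$. In both cases we can fix the leaves so that $|\sum_x\nu(x)F(x)|\le1/4$.

Now \eqref{eq:dual} and \eqref{eq:product} give $\ee\|F\|_*\ge1/2$, and hence
\[
\log(1/\ee)\le1+m\big(\kappa+\log(h+1)\big).
\]
Since $h=\lfloor\frac12\log n\rfloor$, this is \eqref{eq:tradeoff}.

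For the last statement, write $L=\log(1/\ee)$, and suppose that $\log\log n\le\sqrt L$ and $s\le c\log n\sqrt L$. Then \eqref{eq:tradeoff} gives $L\le C(1+c\sqrt L)(1+c)\sqrt L$. This is false when $c$ is small and $n$, and therefore $L$, is large.
\end{proof}

\subsection{Adaptive Estimators}

\begin{corollary}\label{cor:query}
Let $(\log\log n)^2\le\log(1/\ee)\le n^{1/3}$. Suppose that a deterministic algorithm has query access to $x\mapsto\langle u',\Pi(x)u\rangle$, for an unknown program and unknown real unit vectors $u,u'$, and always outputs the mean of this function up to error $\ee$. Then it makes $2^{\Omega(\log n\sqrt{\log(1/\ee)})}$ queries in the worst case.
\end{corollary}

\begin{proof}
The zero function is a valid input. Let $S$ be the set of queries made on it, enlarged by one word if it is empty. We may assume that $|S|=2^s$ with $s\le\sqrt n/2$. As above, with $m=\lceil5(s+2)/h\rceil$ we can choose $F$ to vanish on $S$.

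Write $F/\|F\|_*=\sum_i\alpha_iB_i$ with $\sum_i|\alpha_i|=1$, and take the disjoint union of the programs of the $B_i$. Let $u$ have entry $\sqrt{|\alpha_i|}$ at the start state of $B_i$, and let $u'$ have entry $\mathrm{sign}(\alpha_i)\sqrt{|\alpha_i|}$ at its target. Using $u'$ and $-u'$, we see that both $F/\|F\|_*$ and its negative are valid inputs.

The algorithm gives the same output on both, so $\ee\|F\|_*\ge3/4$. We conclude as in the proof of Theorem~\ref{thm:weighted}.
\end{proof}

\section{The Cost of Operator Amplification}

\subsection{Overview}

\begin{theorem}\label{thm:amp}
For every $\beta\in(0,1]$ there are $c,t_0>0$ such that the following holds. If $t\ge t_0$, $\lambda\ge\sqrt{2/d}$ and $\ee\le d^{-\beta t}$, then every $(\lambda,\ee)$-amplifier $\mu$ on $\ZZ_d^t$ satisfies
\[
\ee^2\cdot|\supp\mu|\ge\min\{d,\lambda^2dt\}^{\,c\log t}.
\]
\end{theorem}

Throughout this section we fix such a $\mu$, and write $L=\log(1/\ee)$ and $\rho=\lambda^2d\ge2$. We use $\mu$ also for marginal and conditional probabilities. We write $\Ent(I)$ for the Shannon entropy of $x_I$ when $x\sim\mu$.

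\paragraph{Proof Idea.}
We divide $[t]$ into intervals. In each interval, our operators record the letters up to a cut, convert the record into a superposition of predictions, and then erase the prediction letter by letter. The letter at the cut can be used by both sides, which yields a gain in every interval. An amplifier can offset these gains only if its intervals are correlated. Refining the partition along the cuts turns this into a recursion, in which each of $\Omega(\log t)$ scales costs additional entropy.

\subsection{Admissible Functions}

Let $I=\{p+1,\dots,q\}$. We call $F:\ZZ_d^I\to\RR$ \emph{admissible} if
\[
F(x)=U_q(x_q)\cdots U_{p+1}(x_{p+1})
\]
for linear maps $U_i(a):E_{i-1}\to E_i$ between finite dimensional Euclidean spaces, where $E_p=E_q=\RR$, $\|U_i(a)\|\le1$ and $\|\Exp_aU_i(a)\|\le\lambda$.

\begin{obsv}\label{obsv:jensen}
Let $\mathcal P$ be a partition of $[t]$ into intervals. For each $I\in\mathcal P$, let $F_I$ be admissible, with $F_I(x_I)>0$ for all $x\in\supp\mu$. Then
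\[
\sum_{I\in\mathcal P}\Exp_{x\sim\mu}\log F_I(x_I)\le-L .
\]
\end{obsv}

\begin{proof}
Concatenating the maps shows that $F=\prod_IF_I$ is admissible on $[t]$. On $E_0\oplus\cdots\oplus E_t$, let $f(a)$ send $E_{i-1}$ to $E_i$ by $U_i(a)$ and annihilate $E_t$. Then $f$ satisfies the hypotheses of \eqref{eq:amp}, and $F(x)$ is an entry of $f(x_t)\cdots f(x_1)$. So $\Exp_\mu F\le\ee$, and we apply Jensen's inequality.
\end{proof}

For $j\in I$, let $x_{\le j}$ and $x_{>j}$ denote the two parts of a word on $I$, and let $I_{\le j}$ and $I_{>j}$ be the corresponding intervals. For $K:\ZZ_d^I\to\RR$, let $K^{(j)}$ be the matrix of values of $K$ with columns indexed by $x_{\le j}$ and rows indexed by $x_{>j}$. Let $K^{(j,a)}$ be its restriction to the columns with $x_j=a$.

\begin{lemma}\label{lem:cuts}
Let $C\subseteq I$ have size $J$. For each $j\in C$, let $K_j:\ZZ_d^I\to\RR$ satisfy $\|K_j^{(j)}\|^2\le M$ and $\|K_j^{(j,a)}\|\le1$ for all $a$.
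\begin{enumerate}[(i)]
\item If $M\le\rho$, then each $K_j$ is admissible.
\item If $M\le(\rho-1)J$, then $\frac1{2J}\sum_{j\in C}K_j$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_i$ and $Q_i$ be the Euclidean spaces whose orthonormal bases are the words on $I_{\le i}$ and on $I_{>i}$, respectively. Let $A_a:P_{i-1}\to P_i$ append the letter $a$. Let $R_a:Q_{i-1}\to Q_i$ remove the first letter of a word if it equals $a$, and annihilate the word otherwise. The maps $A_a$ are isometries with orthogonal ranges, and so are the maps $R_a^*$. Hence
\[
\big\|\Exp_aA_a\big\|=\big\|\Exp_aR_a\big\|=d^{-1/2}.
\]

For (i), use $A_a$ before position $j$, use $K_j^{(j)}A_a=K_j^{(j,a)}$ at position $j$, and use $R_a$ afterwards. The mean at position $j$ has squared norm at most $M/d\le\lambda^2$.

For (ii), the space after position $i$ is the direct sum of $P_i$ and one copy of $Q_i$ for each $j\in C$ with $j\le i$. On reading $a$ at position $i$, we apply $A_a$ to the first summand and $R_a$ to each existing copy. If $i\in C$, we also place $J^{-1/2}K_i^{(i)}A_a\psi$ in the new copy, where $\psi$ is the component of the input in $P_{i-1}$.

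The new copy is orthogonal to the other summands. So a step at $i\in C$ has squared norm at most $1+1/J$, and its mean has squared norm at most $(1+M/J)/d\le\lambda^2$. The other steps are contractions whose means have norm at most $d^{-1/2}$.

After the last position, the $j$-th copy holds the number $J^{-1/2}K_j(x)$. A functional of norm one then outputs $\frac1J\sum_jK_j(x)$. Since $(1+1/J)^{J/2}<2$, multiplying each of the $J$ steps in $C$ by $2^{-1/J}$ makes all steps contractions. This divides the output by $2$.
\end{proof}

For $M\ge1$ and $j\in I$, we define
\begin{equation}\label{eq:kernel}
K_j(x)=\frac{\mu(x_I)}{\sqrt{\mu(x_{\le j})\,\mu(x_{>j})}}\cdot\min\Big\{M,\frac1{\mu(x_j\mid x_{>j})}\Big\}^{1/2}
\end{equation}
when $\mu(x_I)>0$, and $K_j(x)=0$ otherwise. The first factor is the classical maximal correlation kernel. The second factor is the gain from the letter at the cut.

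\begin{lemma}\label{lem:kernel}
The function \eqref{eq:kernel} satisfies $\|K_j^{(j)}\|^2\le M$ and $\|K_j^{(j,a)}\|\le1$.
\end{lemma}

\begin{proof}
For vectors $\psi$ and $\phi$, Cauchy--Schwarz with respect to $\mu$ gives
\[
\Big|\sum_xK_j(x)\psi(x_{\le j})\phi(x_{>j})\Big|^2
\le\|\psi\|^2\sum_{y:\,\mu(y)>0}\phi(y)^2\sum_{a\in\ZZ_d}\min\{M\mu(a\mid y),1\},
\]
where $y$ ranges over words on $I_{>j}$. The inner sum is at most $M$. If we restrict to $x_j=a$, it consists of a single term, which is at most $1$.
\end{proof}

Taking $I=[t]$, $j=t$ and $M=1$, we find that $\sqrt{\mu(x)}$ is admissible. Observation~\ref{obsv:jensen} therefore gives
\begin{equation}\label{eq:base}
\Ent([t])\ge2L\ge2\beta t\log d .
\end{equation}

\subsection{The Gain in One Interval}

Call $j\in[t]$ \emph{informative} if the entropy of $x_j$ given $x_{j+1},\dots,x_t$ is at least $\beta\log d$. These conditional entropies sum to $\Ent([t])$, and each is at most $\log d$. By \eqref{eq:base}, at least $\beta t$ positions are informative. We put
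\[
\gamma=\frac\beta{2\log(6/\beta)},\qquad R=\Big\lfloor\frac12\log(\beta t)\Big\rfloor,\qquad M_*=\min\{d,(\rho-1)2^R\}.
\]
We will use each of the two parameter choices
\begin{equation}\label{eq:choices}
(J,M,\zeta)=(1,\,2,\,1)\qquad\text{and}\qquad(J,M,\zeta)=(2^R,\,M_*,\,\tfrac12).
\end{equation}
For either choice, let $g=\gamma\log M+2\log\zeta$.

\begin{lemma}\label{lem:gain}
Suppose that $I$ contains a set $C$ of $J$ informative positions. Then there is an admissible $F_I$, positive on the support of $\mu$, such that
\[
2\Exp_{x\sim\mu}\log F_I(x_I)\ \ge\ g+\Exp_{j\in C}\big[\Ent(I_{\le j})+\Ent(I_{>j})\big]-2\Ent(I).
\]
\end{lemma}

\begin{proof}
Take $F_I=\zeta\Exp_{j\in C}K_j$, with $K_j$ as in \eqref{eq:kernel}. It is admissible by Lemmas~\ref{lem:cuts} and~\ref{lem:kernel}. By concavity, $\log F_I\ge\log\zeta+\Exp_{j\in C}\log K_j$. Writing $Y=-\log\mu(x_j\mid x_{>j})$, we have
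\[
2\Exp_{x\sim\mu}\log K_j=\Ent(I_{\le j})+\Ent(I_{>j})-2\Ent(I)+\Exp\min\{Y,\log M\}.
\]
It remains to show that the last term is at least $\gamma\log M$.

Conditioning on fewer letters does not decrease entropy, so $\Exp Y\ge\beta\log d$. Also $\Pr[Y>y]\le d\,2^{-y}$ for all $y$. With $k=\log(6/\beta)$, this gives
\[
\Exp\,(Y-k\log d)_+\le\frac{d^{1-k}}{\ln2}\le\frac{\beta}{3\ln2}\le\frac\beta2\log d .
\]
Hence $\Exp\min\{Y,k\log d\}\ge\frac\beta2\log d$. Since $Y\ge0$ and $1\le M\le d$, we conclude that
\[
\Exp\min\{Y,\log M\}\ge\frac{\log M}{k\log d}\,\Exp\min\{Y,k\log d\}\ge\gamma\log M.\qedhere
\]
\end{proof}

\subsection{Proof of the Amplification Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
Fix one of the choices \eqref{eq:choices}. Since $(2^R-1)J\le\beta t$, we can find sets $C_1,\dots,C_{2^R-1}$ of $J$ informative positions each, where $C_i$ lies entirely to the left of $C_{i+1}$. Choose a cut $j_i\in C_i$ uniformly and independently for each $i$.

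For $0\le r\le R$, let $\mathcal P_r$ be the partition of $[t]$ obtained by cutting after $j_i$ for all $i$ divisible by $2^{R-r}$. Define
\[
\Psi_r=2^{-r}\Big(\Exp\sum_{I\in\mathcal P_r}\Ent(I)-2L\Big).
\]
Then $\Psi_0=\Ent([t])-2L$. By subadditivity of entropy and \eqref{eq:base}, we have $\Psi_R\ge0$.

Let $r<R$. Each of the $2^r$ intervals of $\mathcal P_r$ contains exactly one set $C_i$ for which $i$ is an odd multiple of $2^{R-r-1}$. The corresponding cuts $j_i$ are independent of $\mathcal P_r$, and making them produces $\mathcal P_{r+1}$. We apply Lemma~\ref{lem:gain} to each interval with its set $C_i$, use Observation~\ref{obsv:jensen}, and average over $\mathcal P_r$. This yields
\[
-2L\ \ge\ 2^rg+\Exp\sum_{I\in\mathcal P_{r+1}}\Ent(I)-2\Exp\sum_{I\in\mathcal P_r}\Ent(I),
\]
which is the inequality $\Psi_r\ge\Psi_{r+1}+g/2$. Summing over $r$ gives $\Psi_0\ge Rg/2$.

We have $\Ent([t])\le\log|\supp\mu|$. Taking the better of the two choices \eqref{eq:choices},
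\[
\log\big(\ee^2|\supp\mu|\big)\ \ge\ \frac R2\max\{\gamma,\ \gamma\log M_*-2\}\ \ge\ \frac{\gamma^2}8\,R\log M_* .
\]
For the last step, use the second term of the maximum if $\gamma\log M_*\ge4$, and the first term otherwise.

Finally, for $t\ge t_0(\beta)$ we have $2^R\ge2t^{1/3}$. Then $R\ge\frac13\log t$, and since $\rho-1\ge\rho/2$, also $M_*\ge\min\{d,\rho t\}^{1/3}$. The theorem follows with $c=\gamma^2/72$.
\end{proof}

\end{document}
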